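\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Gb}{\overline{\mathsf{G}}}
\newcommand{\IP}{\mathscr{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qen}{\hfill$\triangleleft$}

\title{\bf Interacting Topological Phases and Classifying Spaces:\\ Descent and Kitaev's Conjecture}
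\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Kitaev conjectured that an invertible phase of matter with an on-site symmetry is the same thing as a homotopy class of families of invertible states over the classifying space of the symmetry group. We prove this for interacting bosons and fermions on the lattice $\Z^d$, in every dimension and for every compact Lie group, time-reversing symmetries included. The proof is a descent theorem: deformations which break the symmetry can be replaced by one which preserves it, provided that they form an equivariant family over a $(d+1)$-connected manifold. Only finite-dimensional ancillas are used. As an application we show that the interacting phase of a band insulator depends only on the image of its equivariant K-theory class on a finite stage of the Borel construction. In three dimensions, sixteen copies of ${}^3$He-B and eight copies of the Kane-Mele insulator with chiral symmetry thereby become trivial.
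\end{abstract}

\tableofcontents

\part{Overview}

This part describes the problem and its solution. Section~\ref{s:intro} gives the background, and Section~\ref{s:main} contains the definitions and the precise statements.

\section{Introduction}\label{s:intro}

Topological phases of noninteracting electrons are classified by twisted equivariant K-theory \cite{Kit09,FM}. Within this theory one can ask what a given invariant detects. For the Kane-Mele invariant in three dimensions Bunk and Szabo \cite{BS} found the answer: it obstructs a deformation of the sewing matrix which is not required to respect time-reversal. Behind their result lies a general question. If deformations are allowed to break a symmetry, how much of the symmetry must they remember in order to determine the phase completely?

For interacting systems this question is at the centre of the classification problem, because K-theory no longer gives the right answer \cite{FK}. Kitaev \cite{KitT} proposed that invertible phases with symmetry $\G$ are classified by suitably twisted homotopy classes of maps from $B\G$ to the space of invertible states \emph{without} symmetry. Combined with his proposal that these spaces form a spectrum, this is the generalised cohomology hypothesis \cite{Xi,GJF}. The classifications by group cohomology and by bordism \cite{FH} presuppose it, since they see the symmetry only through $B\G$. The statement is not formal. Its analogue for band insulators is false, as the equivariant K-theory of a point differs from the K-theory of $B\G$.

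Kubota \cite{Ku} constructed Kitaev's spectrum, together with a comparison map from symmetric phases to families over $B\G$ which he calls the SPT index. This map is an isomorphism for $d=1$, where the phases are known explicitly \cite{Og1,KSY}, and he announced its split surjectivity in some cases with $d=2$. In two dimensions there are also rigorous invariants \cite{Og2,So,KS}, among them a many-body Kane-Mele index \cite{BBR}. We know of no proof in the literature that the comparison map is injective, or surjective, in general dimension. Recent work on the passage from free to interacting phases \cite{DKS} takes the field theory classification as an ansatz.

Here we prove that the comparison map is bijective in all dimensions. The proof needs no knowledge of which invertible states exist. We promote the parameter of a family to a slowly varying quantum field, and put that field in a symmetric state without defects.

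The idea of restoring a symmetry by disordering an order parameter with vanishing low homotopy groups is due to Kitaev \cite{KitT} and Wen \cite{Wen}; see also \cite{MFM} and the decorated domain walls of \cite{CLV}. Ancillas which control position-dependent transformations are used in \cite{TPF}, following work of Seifnashri and Shirley. Our gap estimate adapts the method of \cite{MZ,DRS}. The new ingredients are a barycentre construction for invertible states, a symmetric circuit which prepares a defect-free field for any compact group, the cancellation of the Berry phase by local symmetric counterterms, and a reduction to finite-dimensional ancillas.

Part~\ref{p:fam} develops the analysis of families of invertible states. Part~\ref{p:desc} proves the descent theorem and applies it to band insulators. Two longer estimates are deferred to Appendix~\ref{app}.

\section{Main definitions and results}\label{s:main}

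\subsection{Lattice systems and symmetries}

Fix $d\geq1$ and a compact Lie group $\G$, with a continuous homomorphism $\phi\colon\G\to\{\pm1\}$ and a central element $z$ such that $z^2=1$ and $\phi(z)=1$. The element $z$ is fermion parity, and $z=1$ for bosons. We set $\Gb=\G/\langle z\rangle$.

A \emph{system} assigns a finite-dimensional $\Z_2$-graded Hilbert space to each site of $\Z^d$. Its observables form the graded tensor product $C^*$-algebra. In a \emph{$\G$-system} the group acts continuously on each site by even operators, which are unitary or antiunitary according to $\phi$, and $z$ acts as the grading. All states are even. A \emph{product state} is a tensor product of homogeneous vector states.

Let $B_r(x)$ denote the ball in the maximum norm. A \emph{decay function} has the form $f(r)=C\exp(-r^a)$ with $C>0$ and $0<a\leq1$, and we put $f(-1)=f(0)$. An even observable is \emph{$f$-local at $x$} if its norm is at most $f(0)$ and, for each $r$, it lies within $f(r)$ of an even observable supported in $B_r(x)$. A \emph{local interaction} is a collection $(K_x)_{x\in\Z^d}$ of selfadjoint observables with $K_x$ being $f$-local at $x$, for one $f$.

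A \emph{local evolution} is an automorphism $\alpha=\alpha_1$, where
\[
\partial_t\alpha_t(a)=\alpha_t\Big(\iu\sum_x[K_x(t),a]\Big)\ ,\qquad\alpha_0=\mathrm{id}\ ,
\]
and $K(t)$ is a local interaction with a fixed decay function and with terms continuous in $t$. Local evolutions form a group, by concatenation and reversal of time. They are the automorphisms produced by gapped deformations of Hamiltonians \cite{BMNS}, and they are the usual means of defining phases in infinite volume \cite{KS,KSY,BBR}.

In a \emph{family} of local evolutions over a compact metric space $P$, the generators $K_x(t,p)$ share a decay function and are continuous in $p$, uniformly in $x$ and $t$. We call such dependence \emph{equicontinuous}. If $\Gb$ acts on $P$, the family is \emph{symmetric} when
\begin{equation}\label{e:sym}
g\big(K_x(t,p)\big)=\phi(g)\,K_x(t,gp)\ .
\end{equation}
This implies $g\,\alpha_p\,g^{-1}=\alpha_{gp}$.

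\subsection{Families and descent}

\begin{definition}[Invertible state, equivariant family]
A state $\omega$ is \emph{invertible} if $\omega\otimes\omega^-=\Omega\circ\alpha$ for some state $\omega^-$ of another system, a product state $\Omega$ and a local evolution $\alpha$. No symmetry is required of these data.

Let $P$ be a compact metric $\Gb$-space. An \emph{equivariant family} over $P$ consists of invertible states $\omega_p$ of a $\G$-system with $g\cdot\omega_p=\omega_{gp}$, such that each $p_0\in P$ has a compact neighbourhood on which $\omega_p=\omega_{p_0}\circ\alpha_p$ for a family of local evolutions.
\end{definition}

\begin{definition}[Phases]
Two equivariant families over $P$ are \emph{equivalent} if they are related by a symmetric family of local evolutions, after stacking each with an invariant product state and identifying the site spaces equivariantly. The equivalence classes form a commutative monoid $\IP_\G(P)$ under stacking. The monoid of \emph{invertible phases with symmetry $\G$} is $\IP_\G=\IP_\G(\mathrm{pt})$.
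\end{definition}

We show in Corollary~\ref{c:htpy} that equivalence is the same as homotopy after stacking. An invariant state defines a constant family over any $P$. An equivalence between constant families consists of evolutions which individually break the symmetry and are only permuted by it. Our main result says when this weaker relation loses nothing.

\begin{theorem}[Descent]\label{t:descent}
Let $E$ be a closed $(d+1)$-connected manifold with a smooth action of $\Gb$.
\begin{enumerate}
\item[(1)] The map $\IP_\G\to\IP_\G(E)$ is injective.
\item[(2)] Its image consists of the classes whose two pullbacks to $\IP_\G(E\times E)$ agree.
\end{enumerate}
\end{theorem}

Embed $\Gb$ in $\mathsf O(k)$ and let $E_N$ be the Stiefel manifold of orthonormal $k$-frames in $\R^N$. It is $(N-k-1)$-connected, and the quotients $E_N/\Gb$ exhaust $B\Gb$. Equivariant families over the $E_N$ are families over $B\Gb$, twisted by $\phi$ and $z$. We define
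\[
\IP_\G(E\Gb)=\varprojlim_N\,\IP_\G(E_N)\ .
\]
Kitaev's conjecture then takes the form of

\begin{theorem}[Classification]\label{t:class}
For every $d$ and every $(\G,\phi,z)$, passing to constant families gives an isomorphism
\[
\IP_\G\ \xrightarrow{\ \cong\ }\ \IP_\G(E\Gb)\ .
\]
\end{theorem}

This isomorphism does not change the underlying phase without symmetry. It therefore also identifies symmetry protected phases with families of stably short-range entangled states.

\begin{example}
For insulators of type AII one has $\Gb=\mathsf O(2)$. An interacting topological insulator in three dimensions is thus determined, up to equivalence, by the family which it defines over the Grassmannian of planes in $\R^7$. For superconductors of type DIII one has $\Gb=\Z_2$, and $\R\mathbb P^5$ suffices.\qen
\end{example}

\subsection{Band insulators}

Theorem~\ref{t:descent} turns homotopies of matrices into deformations of interacting systems. We show in Theorem~\ref{t:band} that two band insulators lie in the same interacting phase as soon as they become stably homotopic over a $(d+1)$-connected $\Gb$-manifold. In three dimensions this gives

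\begin{theorem}\label{t:sixteen}
The ground state of each of the following lattice Dirac models on $\Z^3$ is equivalent to an invariant product state:
\begin{enumerate}
\item[(1)] sixteen copies of the basic superconductor of type DIII, the lattice model of ${}^3$He-B;
\item[(2)] eight copies of the Kane-Mele insulator, with charge conservation, time-reversal and chiral symmetry all imposed, and hence eight copies of the basic insulator of type AIII;
\item[(3)] four copies of the basic superconductor of type CI.
\end{enumerate}
\end{theorem}

Each of these models has infinite order in K-theory. The numbers $16$, $8$ and $4$ are those predicted by physical arguments \cite{KitT,FCV,WS,MFM}.

\begin{remark}
We do not compute the homotopy type of the space of invertible states, so we prove neither the bordism classification of \cite{FH} nor the minimality of the numbers in Theorem~\ref{t:sixteen}. Translation invariance is not imposed on deformations. The spectrum in \cite{Ku} is built with different conventions, using smooth families of Hamiltonians on lattices with extra directions, and we do not compare the two models.\qen
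\end{remark}

\part{Families of Invertible States}\label{p:fam}

The aim of this part is to average invertible states which are locally close to each other. The averaging has to be canonical, so that it respects all symmetries, and its constants must not depend on the dimensions of the site spaces.

\section{Locality and spectral flow}\label{s:loc}

We use standard consequences of the Lieb-Robinson bound \cite{BMNS,NSY1,NSY2}. They hold for fermions, and also for bounded interactions on infinite-dimensional site spaces. Below $f'$ is a decay function and $C,v$ are constants which depend only on $d$ and $f$. They may change from line to line. Let $K(t)$ and $K'(t)$ be $f$-local interactions with evolutions $\alpha_t$ and $\alpha'_t$, and let $a$ be $f$-local at $x$.

\begin{itemize}
\item[(L1)] The observable $\alpha_t(a)$ is $e^{v|t|}f'$-local at $x$.
\item[(L2)] If $\|K_y-K'_y\|\leq\eta$ for $y\in B_R(x)$, then $\|\alpha_t(a)-\alpha'_t(a)\|\leq e^{v|t|}\big(C(1+R)^d\eta+f'(R)\big)$.
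\item[(L3)] For each $\gamma>0$ there are real functions $w$ and $W$ of order $\exp(-|t|^{1/2})$, with $\int w=1$ and $W$ odd, which have the following properties. If a matrix $H$ has a simple lowest eigenvalue with gap at least $\gamma$, its ground state is an eigenvector of
\[
\mathcal F_H(a)=\int w(t)\,e^{\iu tH}a\,e^{-\iu tH}\,\dd t
\]
for every $a$. Along a differentiable path $H_s$ of such matrices, the ground state is transported by the generator $\int W(t)\,e^{\iu tH_s}(\partial_sH_s)\,e^{-\iu tH_s}\,\dd t$.
\end{itemize}

Here (L2) follows from (L1) and Duhamel's formula. Splitting the integrals at a suitable value of $|t|$ shows that integration against $w$ or $W$ preserves locality, and preserves the continuous and local dependence on the interaction expressed by (L2).

For local interactions $h^0$ and $h^1$ let $\tau^s_t$ be the dynamics of $(1-s)h^0+sh^1$. The \emph{spectral flow from $h^0$ to $h^1$}, with parameter $\gamma$, is the local evolution generated by
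\begin{equation}\label{e:flow}
K_x(s)=\int W(t)\,\tau^s_t(h^1_x-h^0_x)\,\dd t\ .
\end{equation}
It is defined whether or not there is a gap. Since $W$ is odd, $g(K_x)$ equals $\phi(g)$ times the generator associated with $g(h^0)$ and $g(h^1)$, in accordance with \eqref{e:sym}.

\section{Parent Hamiltonians and barycentres}

For a product state $\Omega$ let $n_x$ be the projection onto the orthogonal complement of its vector at $x$. We write $(\kappa*h)_x=\sum_y\kappa(|x-y|)\,h_y$ and $\|\kappa\|_1=\sum_y\kappa(|y|)$. If $\omega\otimes\omega^-=\Omega\circ\alpha$, we put
\[
\nu_x=\alpha^{-1}(n_x)\ ,\qquad\nu^+_x=(\mathrm{id}\otimes\omega^-)(\nu_x)\ ,\qquad\nu^-_x=(\omega\otimes\mathrm{id})(\nu_x)\ .
\]

\begin{definition}[Parent]
A \emph{parent} of an invertible state $\omega$ is a local interaction $h$ with
\[
h_x\geq0\ ,\qquad\omega(h_x)=0\ ,\qquad\nu^+_x\leq(f*h)_x\ .
\]
The pair $(\omega,h)$ is \emph{$f$-controlled} if in addition $h$ and the generator of $\alpha$ are $f$-local.
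\end{definition}

For example, $\nu^+$ is a parent. If $\beta$ is a local evolution with $f$-local generator, then $(\omega\circ\beta,\beta^{-1}(h))$ is $f'$-controlled. The pair $(g\cdot\omega,g(h))$ is $f$-controlled for $g\in\G$: let $g$ act on the auxiliary system trivially or by a complex conjugation.

\begin{lemma}\label{l:parent}
Let $(\omega,h)$ be $f$-controlled, let $a$ be selfadjoint and $f$-local at $x$, and let $0<\epsilon\leq f(0)$. All bounds and rates below depend only on $d$ and $f$.
\begin{enumerate}
\item[(1)] If $\omega(a^2)=0$ and $a\leq\epsilon$, then $a\leq(\kappa*h)_x$, where $0\leq\kappa\leq f'$ and $\|\kappa\|_1\to0$ as $\epsilon\to0$.
\item[(2)] If $a\geq0$ and $\omega(a)\leq\epsilon$, there is an $f'$-local $a'\geq0$ with $\omega(a')=0$, and $\|a-a'\|\to0$ as $\epsilon\to0$.
\item[(3)] One has $\nu_x\leq\big(f'*(\nu^++\nu^-)\big)_x$.
\end{enumerate}
\end{lemma}

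By part~(1) any two parents of a state dominate each other. Hence an average of uniformly controlled parents of one state is again a parent of it.

A state $\omega$ is a \emph{ground state} of $h$ if $\sum_x\omega(A^*[h_x,A])\geq0$ for all finitely supported $A$, even or odd. Every invertible state is a ground state of its parents. We can now state our averaging result. Its proof and that of Lemma~\ref{l:parent} are given in Appendix~\ref{app}.

\begin{proposition}[Barycentres]\label{p:bary}
For every $f$ there are $\epsilon,\gamma>0$ with the following property. Let $(\omega_p,h(p))$ be $f$-controlled pairs on one system, with $h_x(p)$ continuous on a compact metric space $P$, and suppose that
\begin{equation}\label{e:close}
\omega_p\big(h_x(q)\big)\leq\epsilon\qquad\text{for all }p,q\in P\text{ and }x\in\Z^d\ .
\end{equation}
Then for each probability measure $\mu$ on $P$ the interaction $h(\mu)=\int h(p)\,\dd\mu(p)$ has a unique ground state $\omega_\mu$. The spectral flow $\sigma$ from $h(\mu_0)$ to $h(\mu_1)$, with parameter $\gamma$, satisfies $\omega_{\mu_0}\circ\sigma=\omega_{\mu_1}$.
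\end{proposition}

\begin{corollary}\label{c:htpy}
\begin{enumerate}
\item[(1)] Every equivariant family has uniformly controlled and equicontinuous parents $h(p)$ with $g(h_x(p))=h_x(gp)$.
\item[(2)] The two ends of an equivariant family over $P\times[0,1]$ are related by a symmetric family of local evolutions.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) On a neighbourhood where $\omega_p=\omega_{p_0}\circ\alpha_p$, transport a parent of $\omega_{p_0}$ by $\alpha_p^{-1}$. Combine finitely many such choices by a partition of unity to obtain $h^0(p)$, and set $h_x(p)=\int_\G g^{-1}(h^0_x(gp))\,\dd g$.

(2) With these parents, $\omega_{p,s}(h_x(p,s'))\leq\|h_x(p,s')-h_x(p,s)\|$. So any two states with $|s-s'|$ small satisfy \eqref{e:close}. Subdivide $[0,1]$ and compose the spectral flows between consecutive parents.
\end{proof}

Conversely, a symmetric family of local evolutions traces out an equivariant family over $P\times[0,1]$.

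\part{Descent}\label{p:desc}

Both halves of Theorem~\ref{t:descent} follow from one construction, which occupies Section~\ref{s:core}. We draw the consequences in Section~\ref{s:cons}.

\section{Disordering the order parameter}\label{s:core}

\begin{theorem}\label{t:core}
Let $E$ be as in Theorem~\ref{t:descent} and let $(\omega_p)$ be an equivariant family over $P$. Suppose there is a symmetric family of local evolutions $\alpha_{e,p}$ over $E\times P$ such that $\omega_p\circ\alpha_{e,p}$ does not depend on $p$.

Then there are a finite-dimensional purely even $\G$-space with an invariant unit vector, defining a product state $\one$, and a symmetric family of local evolutions $\vartheta_p$ over $P$, such that $(\one\otimes\omega_p)\circ\vartheta_p$ is an invariant state which does not depend on $p$.
\end{theorem}

We fix parents $h(p)$ as in Corollary~\ref{c:htpy}, an invariant probability measure $\mu$ on $P$, and a point $e_0\in E$. We embed $E$ equivariantly in an orthogonal representation of $\Gb$, by the Mostow-Palais Theorem, and give it the normalised Riemannian measure. The nearest-point retraction $\varrho$ of a small tubular neighbourhood onto $E$ is equivariant and Lipschitz.

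\subsection{Slowly varying fields}

From now on $e$ denotes a \emph{field}, i.e.\ a map $\Z^d\to E$. Let $\F_\delta$ be the set of fields with $|e(x)-e(y)|<\delta$ on every nearest-neighbour bond. We write $e\sim e'$ if two fields differ at finitely many sites.

A field-dependent observable $a(e)$ is \emph{local at $x$} if, for some $f$, each $a(e)$ is $f$-local at $x$ and $\|a(e)-a(e')\|\leq f(r)$ whenever $e=e'$ on $B_r(x)$. By Section~\ref{s:loc}, evolutions and spectral flows preserve this property. They also preserve equicontinuity in $(e,p)$, where fields carry the supremum metric.

Let $\alpha_p(e)$ be generated by $K_x(t,e(x),p)$, where $K$ generates the given family. The number
\[
\omega_p\big(\alpha_p(e)\,\alpha_q(e)^{-1}(h_x(q))\big)
\]
vanishes for constant fields. Compare $e$ with the constant field $e(x)$ using (L2). This shows that the number is uniformly small for $e\in\F_\delta$ when $\delta$ is small. We fix $\delta$ so that Proposition~\ref{p:bary} applies to the pairs $\big(\omega_p\circ\alpha_p(e),\,\alpha_p(e)^{-1}(h(p))\big)$ for each $e\in\F_\delta$.

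For an arbitrary field let $\sigma_p(e)$ be the spectral flow from $\alpha_p(e)^{-1}(h(p))$ to its $\mu$-average over $P$, and put $\beta_p(e)=\alpha_p(e)\,\sigma_p(e)$. The generator $M_x(t,e,p)$ of $\beta_p(e)$ is local and equicontinuous, and
\[
g\big(M_x(t,e,p)\big)=\phi(g)\,M_x(t,ge,gp)\ .
\]
By Proposition~\ref{p:bary}, the evolution $\beta_{pq}(e)=\beta_p(e)\,\beta_q(e)^{-1}$ satisfies
\begin{equation}\label{e:exact}
\omega_p\circ\beta_{pq}(e)=\omega_q\qquad\text{for all }e\in\F_\delta\ .
\end{equation}

Once fields are superposed, the phases hidden in \eqref{e:exact} matter. Let $\beta(e)$ be any evolution with a local field-dependent generator, and let $U_\Lambda(e)$ be the unitary generated by its terms with $x$ in a finite set $\Lambda$. For $e\sim e'$ the sum $\Delta(t)$ of the differences of the generators at $e'$ and at $e$ converges in norm. Hence
\[
\Gamma(e,e')=\lim_\Lambda\,U_\Lambda(e)^*\,U_\Lambda(e')
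\]
exists, and it is the solution at $t=1$ of
\begin{equation}\label{e:Gamma}
\iu\,\partial_t\Gamma_t=\beta_t(e)\big(\Delta(t)\big)\,\Gamma_t\ ,\qquad\Gamma_0=1\ .
\end{equation}
It satisfies $\beta(e')(a)=\Gamma^*\beta(e)(a)\Gamma$ and $\Gamma(e,e')\Gamma(e',e'')=\Gamma(e,e'')$. Let $\Gamma_{pq}$ be this cocycle for $\beta_{pq}$, and set
\[
R_{pq}(e,e')=\omega_p\big(\Gamma_{pq}(e,e')\big)\ .
\]

\begin{lemma}\label{l:R}
\begin{enumerate}
\item[(1)] For $e\sim e'\sim e''$ in $\F_\delta$ one has $|R_{pq}(e,e')|=1$ and
\begin{gather*}
R_{pq}(e,e')\,R_{pq}(e',e'')=R_{pq}(e,e'')\ ,\qquad R_{pq}\,R_{qr}=R_{pr}\ ,\\
R_{gp,gq}(ge,ge')=R_{pq}(e,e')^{\phi(g)}\ .
\end{gather*}
\item[(2)] On pairs of arbitrary fields which agree outside a fixed finite set, $R_{pq}$ is continuous for the product topology. On pairs which differ only at $x$, it is local at $x$, equicontinuous in $(p,q)$, and tends to $1$ uniformly as $|e(x)-e'(x)|\to0$.
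\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{e:exact} the even unitary $\Gamma_{pq}(e,e')$ preserves $\omega_p$, and hence the pure state $\omega_p\otimes\omega_p^-$. So it has the GNS vector as an eigenvector, with eigenvalue $R_{pq}(e,e')$. The first two identities now follow from the cocycle property and from $\Gamma_{pr}=\beta_{pq}(e)(\Gamma_{qr})\,\Gamma_{pq}$. The third follows from the covariance of $M$.

(2) Suppose that $e$ and $e'$ differ only at $x$. The contribution of the site $y$ to $\Delta(t)$ is bounded by $f'(|x-y|)$, and also by the modulus of continuity of the generator evaluated at $|e(x)-e'(x)|$. Thus $\Delta(t)$ is local at $x$, equicontinuous, and small when $e'(x)$ is close to $e(x)$. By \eqref{e:Gamma} and (L2) the same holds for $\Gamma_{pq}-1$. Finite sets are treated one site at a time. Finally, $p\mapsto\omega_p(a)$ is equicontinuous on $f'$-local observables by (L2).
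\end{proof}

\subsection{A symmetric state without defects}\label{s:anc}

Divide $\R^d$ into cubes with vertices in $L\Z^d$, and divide $\R^d\times[0,L]^m$ accordingly. The integer $L$ will be large. A map from a union of such cubes to $E$ is \emph{$\lambda$-slow} if it is $\lambda/L$-Lipschitz on each cube.

\begin{lemma}\label{l:ext}
For every $\lambda$ there is a $\lambda'$, independent of $L$, with the following property. A $\lambda$-slow map defined on a subcomplex of a cubical complex of dimension at most $d+2$ has a $\lambda'$-slow extension. On each new cube the extension is a Borel function of its boundary values.
\end{lemma}

\begin{proof}
Send new vertices to $e_0$, rescale to $L=1$ and proceed by induction on the dimension $k$. The maps $\partial[-\frac12,\frac12]^k\to E$ with a given Lipschitz bound form a compact set. Choose a fine finite net $u_1,\dots,u_m$ in it. Since $\pi_{k-1}(E)$ is trivial, each $u_i$ has a continuous extension. Approximating it and applying $\varrho$ gives a Lipschitz extension $\tilde u_i$. Given $u$, take the first $u_i$ close to it and extend $u$ by
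\[
ty\longmapsto\varrho\big(\tilde u_i(ty)+t\,(u(y)-u_i(y))\big)\ ,\qquad t\in[0,1]\ .\qedhere
\]
\end{proof}

If a field has small differences across the bonds of a closed cell, let $\hat e$ be its multilinear interpolation on unit cubes, followed by $\varrho$. This operation is equivariant. Using it together with Lemma~\ref{l:ext}, we choose constants $1=\lambda_0\leq\lambda_1\leq\dots\leq\lambda_d$ such that the following holds for all large $L$: a field on the boundary of a $k$-cell with bond differences below $\lambda_{k-1}/L$ extends over the cell with bond differences below $\lambda_k/L$.

Call a field \emph{admissible} on a closed cell if, for every $k$, its bond differences on each $k$-dimensional face are below $\lambda_k/L$. The cell itself counts as a face. Let $S$ be the invariant set of fields which are admissible on all cells.

Place an ancilla $\mathrm L^2(E)$ at each site. The group acts by translation, combined with complex conjugation when $\phi(g)=-1$. Let $\one$ be the product state of the constant functions. We prepare a state supported on $S$ by $d$ layers of gates.

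Consider a $k$-cell $\Sigma$ with $k\geq1$ and a field on its boundary. Let $O$ be the open set of interior values which make the field admissible on $\Sigma$. It is nonempty if the field is admissible on the proper faces. Let $\chi_\Sigma$ be the $\mathrm L^2$-normalised indicator function of $O$, or the constant $1$ if $O$ is empty. Write $\chi_\Sigma=\cos\theta\cdot1+\sin\theta\cdot u$, with $u$ a real unit vector orthogonal to $1$ and $0\leq\theta\leq\pi/2$. The generator
\[
\iu\,\theta\,\big(|u\rangle\langle1|-|1\rangle\langle u|\big)\ ,
\]
controlled by the boundary values, rotates $1$ into $\chi_\Sigma$. It is bounded, imaginary and equivariant, so it satisfies \eqref{e:sym}. Gates with the same $k$ commute, as they share only control variables. Applying the layers $k=1,\dots,d$ in turn is a symmetric local evolution. It takes $\one$ to a state $\Phi$.

We need one property of $\Phi$. Let $X$ be a finite set of sites. Let $Y$ be a finite union of closed cells which includes all cells meeting $X$, and put $\Phi_Y=\prod_{\Sigma\subset Y}\chi_\Sigma$. The gates outside $Y$ can be applied last, and they use variables in $Y\setminus X$ only as controls. So on observables in $Y$ which are diagonal outside $X$, the state $\Phi$ is given by the vector $\Phi_Y$.

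The densities $\Phi_Y(e)\Phi_Y(e')$, on pairs of fields agreeing outside $X$, are consistent as $Y$ grows. They define a finite positive measure $\mathfrak m_X$ concentrated on $S\times S$. For an observable which is diagonal outside $X$ and has a bounded kernel $A(e,e')$, uniformly approximable by kernels depending on finitely many sites, we obtain
\begin{equation}\label{e:measure}
\Phi(A)=\int_{S\times S}A(e,e')\,\dd\mathfrak m_X(e,e')\ .
\end{equation}

\subsection{Cancelling the Berry phase}

The cocycle $R_{pq}$ is a lattice version of a Wess-Zumino term for the field $e$. The vanishing of $\pi_{d+1}(E)$ allows us to remove it by local counterterms.

\begin{proposition}\label{p:WZ}
For $L$ large there are real Borel functions $b_x(e,p)$, uniformly local at $x$ and equicontinuous in $p$, with $b_x(ge,gp)=\phi(g)\,b_x(e,p)$, such that
\[
\Theta_p(e,e')=\sum_x\big(b_x(e',p)-b_x(e,p)\big)
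\]
satisfies $R_{pq}(e,e')=\exp\iu\big(\Theta_p(e,e')-\Theta_q(e,e')\big)$ for all $e\sim e'$ in $S$. If $e,e'\in S$ differ only at $x$, then $\Theta_p(e,e')\to0$ uniformly as $|e(x)-e'(x)|\to0$.
\end{proposition}

\begin{proof}
For $e\in S$ the interpolation $\hat e$ is slow, with a constant independent of $L$. Lemma~\ref{l:ext} gives a contraction $C_e\colon\R^d\times[0,L]\to E$ from $e_0$ to $\hat e$. Over each closed cell it depends only on the values of $e$ in that cell. For an arbitrary field we define $C_e(x,\tau)$ by the same rule if $e$ is admissible on the smallest cell containing $x$, and as $e_0$ otherwise.

For $e\sim e'$ in $S$ the lemma also gives a homotopy $\ell\colon\R^d\times[0,L]\to E$ from $\hat e$ to $\hat e'$ which is stationary on all but finitely many cells. If $e$ and $e'$ differ at one site, another such homotopy is obtained by applying $\varrho$ to the straight line between their multilinear interpolations. Fix $\lambda$ such that all these contractions and homotopies are $\lambda$-slow. By a \emph{path} we mean any $\lambda$-slow homotopy which is stationary on all but finitely many cells.

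Let $\lambda'\geq\lambda$ be given by Lemma~\ref{l:ext}. Choose $L$ so large that $2\lambda'/L<\delta$, and that $|R_{pq}-1|\leq\frac12$ whenever one site is changed by at most $\lambda'/L$.

Enumerate $\Z^d$ by the natural numbers. For $0\leq j<L$ let $e^{j,x}$ be the field equal to $C_e(y,j+1)$ at the sites $y$ preceding $x$, and to $C_e(y,j)$ at the others. Let $e^{j,x+}$ be obtained by advancing the site $x$ as well. With the principal branch of the argument, set
\[
b^{pq}_x(e)=\sum_{j=0}^{L-1}\arg R_{pq}\big(e^{j,x},e^{j,x+}\big)\ .
\]
By Lemma~\ref{l:R}(2) this function is Borel, local at $x$ and equicontinuous in $(p,q)$.

For a path $\ell$ from $\hat e$ to $\hat e'$, let $\Theta_{pq}(\ell)$ be the total change of the argument of $R_{pq}(e,\ell(\cdot,s))$ as $s$ runs through $[0,L]$. We claim that
\begin{equation}\label{e:stokes}
\Theta_{pq}(\ell)=\sum_x\big(b^{pq}_x(e')-b^{pq}_x(e)\big)\ .
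\end{equation}
Define $D$ on the boundary of $\R^d\times[0,L]^2$ by
\[
D(\cdot,\tau,0)=C_e(\cdot,\tau)\ ,\quad D(\cdot,\tau,L)=C_{e'}(\cdot,\tau)\ ,\quad D(\cdot,0,s)=e_0\ ,\quad D(\cdot,L,s)=\ell(\cdot,s)\ .
\]
Over the closed cells on which $\ell$ is stationary we have $C_e=C_{e'}$, and there we extend $D$ constantly in $s$. Over the remaining cells we use Lemma~\ref{l:ext}. This is the only place where cubes of dimension $d+2$ occur.

For a function $T\colon\Z^d\to[j,j+1]$, the fields $D_{T,s}(x)=D(x,T(x),s)$ lie in $\F_\delta$, and they depend on $s$ only within a fixed finite set. Let $\theta(T)$ be the total change of the argument of $R_{pq}(D_{T,0},D_{T,s})$ in $s$. It is continuous in $T$ for the product topology. Now raise $T$ from $j$ to $j+1$, one site at a time. At the site $x$ the variables $(T(x),s)$ fill a rectangle, on which the cocycle $R_{pq}$ has a continuous argument. So $\theta$ changes by
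\[
\arg R_{pq}\big(e'^{\,j,x},e'^{\,j,x+}\big)-\arg R_{pq}\big(e^{j,x},e^{j,x+}\big)\ .
\]
Summing over $x$ and $j$ proves \eqref{e:stokes}, since $\theta(0)=0$ and $\theta(L)=\Theta_{pq}(\ell)$.

Thus $\Theta_{pq}(\ell)=\Theta_{pq}(e,e')$ depends only on the endpoints, and $R_{pq}=\exp(\iu\,\Theta_{pq})$. The image of a path under $g$ is a path. Lemma~\ref{l:R}(1) therefore gives the identities of real numbers
\[
\Theta_{pq}+\Theta_{qr}=\Theta_{pr}\ ,\qquad\Theta_{gp,gq}(ge,ge')=\phi(g)\,\Theta_{pq}(e,e')\ .
\]
Define
\[
b_x(e,p)=\int_\G\int_P\phi(g)\,b^{gp,q}_x(ge)\,\dd\mu(q)\,\dd g\ .
\]
This function is covariant, and \eqref{e:stokes} gives $\Theta_p=\int\Theta_{pq}\,\dd\mu(q)$. Hence $\Theta_p-\Theta_q=\Theta_{pq}$. The last assertion follows by evaluating $\Theta_{pq}$ on the straight-line path and using Lemma~\ref{l:R}(2).
\end{proof}

We now fix $L$. Regard $M_x(t,e,p)+b_x(e,p)$ as an observable of the system with ancillas, acting on them by multiplication. It generates a symmetric family of local evolutions $\boldsymbol\beta_p$ over $P$.

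\begin{proposition}\label{p:rotor}
The state $\Psi=(\Phi\otimes\omega_p)\circ\boldsymbol\beta_p$ does not depend on $p$.
\end{proposition}

\begin{proof}
Let $A$ be an operator with bounded kernel on the ancillas in a finite set $X$, and let $a$ be a finitely supported observable of the original system. Passing to the limit from the unitaries $U_\Lambda$ shows that $\boldsymbol\beta_p\boldsymbol\beta_q^{-1}(A\otimes a)$ is diagonal outside $X$, with kernel
\[
A(e,e')\ \beta_{pq}(e)(a)\ \Gamma_{pq}(e,e')\ \exp\iu\big(\Theta_q(e,e')-\Theta_p(e,e')\big)\ .
\]
For $e,e'\in S$ its expectation in $\omega_p$ is $A(e,e')\,\omega_q(a)$, by \eqref{e:exact}, the eigenvector property of $\Gamma_{pq}$ and Proposition~\ref{p:WZ}. By \eqref{e:measure}, the states $(\Phi\otimes\omega_p)\circ\boldsymbol\beta_p\boldsymbol\beta_q^{-1}$ and $\Phi\otimes\omega_q$ agree on $A\otimes a$. Both are locally normal, so they coincide.
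\end{proof}

\subsection{Finite-dimensional ancillas}

It remains to replace $\mathrm L^2(E)$ by a finite-dimensional space. The circuit of Section~\ref{s:anc} followed by $\boldsymbol\beta_p$ is a symmetric family of local evolutions. Denote its generator by $Q_x(t,p)$ and its trajectory by $\Psi_{p,t}$, so that $\Psi_{p,0}=\one\otimes\omega_p$ and $\Psi_{p,1}=\Psi$.

\begin{lemma}\label{l:tight}
For every $\eta>0$ there is a $\G$-invariant projection $\Pi$ of finite rank on $\mathrm L^2(E)$, fixing the constants, such that $\Psi_{p,t}(1-\Pi_x)\leq\eta$ for all $p$, $t$ and $x$.
\end{lemma}

\begin{proof}
Let $I^\rho$ be the projection onto the functions which are constant on the pieces of a finite Borel partition of $E$ of mesh $\rho$. It tends strongly to $1$ as $\rho\to0$. During the circuit the state of the ancillas is $L$-periodic, with one-site density matrices continuous in $t$. So on this part of the trajectory $\Psi_{p,t}(I^\rho_x)\to1$ uniformly. On the second part, \eqref{e:measure} gives
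\[
\Psi_{p,t}(I^\rho_x)=\int_{S\times S}I^\rho\big(e(x),e'(x)\big)\,\omega_p\big(\Gamma_t(e,e')\big)\,\dd\mathfrak m_{\{x\}}\ ,
\]
where $\Gamma_t$ is the cocycle of the generator $M+b$. The kernel of $I^\rho$ is nonnegative and vanishes unless $|e(x)-e'(x)|\leq\rho$. For such pairs in $S$, the cocycle $\Gamma_t$ is uniformly close to $1$, by \eqref{e:Gamma} and the last assertion of Proposition~\ref{p:WZ}. Hence $\Psi_{p,t}(I^\rho_x)-\Phi(I^\rho_x)\to0$ uniformly.

Fix a small $\rho$. By the Peter-Weyl Theorem for real functions on $E$, there is an invariant $\Pi$ of finite rank which fixes the constants and makes $\|(1-\Pi)I^\rho\|$ as small as we please.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:core}]
Write $Q_y=\sum_{r\geq0}Q_{y,r}$, where $Q_{y,r}$ is supported in $B_r(y)$ and $\|Q_{y,r}\|\leq f'(r)$. We do this covariantly, by taking differences of the partial expectations defined by $\one$ and the normalised trace. Let $\Pi_{y,r}$ be the product of the $\Pi_x$ over $B_r(y)$, and set
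\[
Q'_y=\sum_r\Pi_{y,r}\,Q_{y,r}\,\Pi_{y,r}\ .
\]
This generates a symmetric family of local evolutions $\vartheta'_p$ which fix every $\Pi_x$. Its decay function does not depend on $\Pi$. Put $\Psi'_p=(\one\otimes\omega_p)\circ\vartheta'_p$.

Let $a$ be $f$-local and commute with every $\Pi_x$. Let $a(t)$ be its Heisenberg evolution under $Q'$ over the interval $[t,1]$. Then
\[
\Psi(a)-\Psi'_p(a)=\iu\int_0^1\sum_{y,r}\Psi_{p,t}(c_{y,r})\,\dd t\ ,\qquad c_{y,r}=\big[Q_{y,r}-\Pi_{y,r}Q_{y,r}\Pi_{y,r}\,,\,a(t)\big]\ .
\]
As $a(t)$ commutes with $\Pi_{y,r}$, we have $\Pi_{y,r}\,c_{y,r}\,\Pi_{y,r}=0$. By Lemma~\ref{l:tight} and the Schwarz inequality, $|\Psi_{p,t}(c_{y,r})|\leq2\,\|c_{y,r}\|\,(\eta\,|B_r|)^{1/2}$. Summing with the help of (L1) gives
\begin{equation}\label{e:trunc}
|\Psi(a)-\Psi'_p(a)|\leq C\,\eta^{1/2}\ ,
\end{equation}
with $C$ independent of $\Pi$. Apply this to
\[
h'_x(q)=(\vartheta'_q)^{-1}\big(h_x(q)+1-|1\rangle\langle1|_x\big)\ .
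\]
Since $\Psi'_q(h'_x(q))=0$, we obtain $\Psi'_p(h'_x(q))\leq2C\eta^{1/2}$ for all $p$ and $q$.

Now restrict every ancilla to the range of $\Pi$. The pairs $(\Psi'_p,h'(p))$ are controlled by a decay function which does not depend on $\Pi$. For small $\eta$ they therefore satisfy \eqref{e:close}. Let $\sigma_p$ be the spectral flow from $h'(p)$ to $h'(\mu)$. Then $\vartheta_p=\vartheta'_p\,\sigma_p$ is a symmetric family which takes each $\one\otimes\omega_p$ to the unique ground state of $h'(\mu)$. This state is invariant because $h'(\mu)$ is.
\end{proof}

\section{Classification and applications}\label{s:cons}

\subsection{Proofs of the descent and classification theorems}

\begin{proof}[Proof of Theorem~\ref{t:descent}]
(1) Let the invariant states $\omega_0$ and $\omega_1$ define equivalent families over $E$. After stacking with product states, $\omega_0\circ\alpha_e=\omega_1$ for a symmetric family over $E$. Apply Theorem~\ref{t:core} with $P=\{0,1\}$, $\alpha_{e,0}=\alpha_e$ and $\alpha_{e,1}=\mathrm{id}$. It shows that $\omega_0$ and $\omega_1$ are equivalent to the same invariant state.

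(2) Constant families have equal pullbacks. Conversely, an equivalence of the two pullbacks is, after stacking, a symmetric family with $\omega_p\circ\alpha_{e,p}=\omega_e$. Apply Theorem~\ref{t:core} with $P=E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
For $N\geq k+d+2$ the manifold $E_N$ is $(d+1)$-connected, so injectivity follows from Theorem~\ref{t:descent}(1).

The two projections $E_N\times E_N\to E_N\subset E_{2N}$ are equivariantly homotopic. Indeed, the frames $(e\cos t,e'\sin t)$ lead from $(e,0)$ to $(0,e')$, and the frames $(e'\sin t,e'\cos t)$ lead on to $(e',0)$. Let $(\xi_N)$ be an element of the inverse limit. As $\xi_N$ is the restriction of $\xi_{2N}$, its two pullbacks agree by Corollary~\ref{c:htpy}(2). By Theorem~\ref{t:descent}(2) it comes from an element of $\IP_\G$. By injectivity, this element does not depend on $N$.
\end{proof}

\subsection{Band insulators in the presence of interactions}

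Let $V$ be a real orthogonal representation of $\G$ on which $z$ acts as $-1$. It describes the Majorana modes at one site. A \emph{band Hamiltonian over $P$} is a continuous map $A$ from $\mathbb T^d\times P$ to the invertible skewadjoint endomorphisms of $V\otimes\mathbb C$ such that
\[
\overline{A(k,p)}=A(-k,p)\qquad\text{and}\qquad g\,A(k,p)\,g^{-1}=\phi(g)\,A(k,gp)\ .
\]
It has \emph{finite range} if it is a trigonometric polynomial in $k$ of bounded degree. Its quasi-free ground state $\omega_A$ is determined by the complex structure $J=A(-A^2)^{-1/2}$. For $P=\mathrm{pt}$, the Fock space of $(V,J(0))$ serves as the site space of a $\G$-system.

Call two band Hamiltonians $A$ and $A'$ over a point, on the same $V$, \emph{stably homotopic over $E$} if $A\oplus B$ and $A'\oplus B$ are homotopic through band Hamiltonians over $E$, for some constant $B$. In Karoubi's description of K-theory, this is the vanishing of their difference class after pullback from $\mathbb T^d$ to $\mathbb T^d\times E$.

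\begin{theorem}\label{t:band}
Let $E$ be as in Theorem~\ref{t:descent}. If two band Hamiltonians of finite range are stably homotopic over $E$, then their ground states define the same element of $\IP_\G$.
\end{theorem}

\begin{proof}
Replace the homotopy by a Fej\'er mean in $k$ of high order, and join its ends to the original ones by straight lines. This gives a band Hamiltonian of finite range over $E\times[0,1]$. We check that its ground states form an equivariant family.

Nearby Hamiltonians are joined by a segment of invertible ones. The corresponding $J_t$ is analytic in a complex strip around $\mathbb T^d$. It is transported by the real skewadjoint generator $-\frac12\dot J_tJ_t$, whose kernel decays exponentially and depends continuously on the endpoints. Its second quantisation is the required family of local evolutions. The same construction, applied to
\[
\cos t\begin{pmatrix}J&0\\0&-J\end{pmatrix}+\sin t\begin{pmatrix}0&-1\\1&0\end{pmatrix}\ ,
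\]
shows that the states are invertible. Since $\omega_B$ is an invariant product state, the result follows from Corollary~\ref{c:htpy}(2) and Theorem~\ref{t:descent}(1).
\end{proof}

\subsection{Time-reversal symmetry in three dimensions}

With $\varepsilon=\iu\sigma_y$, consider the five anticommuting real matrices
\[
\gamma_1=\sigma_x\otimes1\ ,\quad\gamma_2=\sigma_z\otimes1\ ,\quad\gamma_3=\varepsilon\otimes\varepsilon\ ,\quad m_0=\varepsilon\otimes\sigma_x\ ,\quad T=\varepsilon\otimes\sigma_z\ .
\]
Time-reversal acts by $T$, with $\phi(T)=-1$ and $T^2=z$. On $\R^4\otimes\R^n$, a \emph{mass} is an orthogonal complex structure $m$ which anticommutes with the $\gamma_j$. Put $u(k)=\prod_j\frac12(1+\cos k_j)$ and
\[
A_m(k)=\iu\sum_{j=1}^3\sin k_j\,\gamma_j+(1-u(k))\,m_0+u(k)\,m\ .
\]
The first term anticommutes with the rest. It is invertible away from the eight time-reversal invariant momenta, and at these the rest equals $m$ or $m_0$. So $A_m$ is invertible for every mass. Scaling away the first term deforms $A_{m_0}$ to the constant $m_0$. The Hamiltonian $A_{-m_0}$ has one band inversion, at $k=0$, and consists of $n$ copies of the lattice model of ${}^3$He-B.

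\begin{proof}[Proof of Theorem~\ref{t:sixteen}]
Take $n=16$, and let $\Gamma_1,\dots,\Gamma_9$ be anticommuting real symmetric involutions of $\R^{16}$. They define the spin representation of $\mathsf{Spin}(9)$. Let $\G$ be generated by $T$ and $\mathsf{Spin}(9)$. It acts on $S^8$, with $T$ as the antipodal map and $\mathsf{Spin}(9)$ by rotations. The masses
\[
m(t,e)=\cos(\pi t)\,m_0\otimes1+\sin(\pi t)\,T\otimes\sum_{i=1}^9e_i\,\Gamma_i\ ,\qquad t\in[0,1]\ ,\quad e\in S^8\ ,
\]
satisfy $g\,m(t,e)\,g^{-1}=\phi(g)\,m(t,ge)$. Hence $A_{m_0}$ and $A_{-m_0}$ are homotopic over $S^8$. This sphere is $4$-connected, so by Theorem~\ref{t:band} the ground state of $A_{-m_0}$ is $\G$-equivalent to a product state. It remains to restrict to subgroups.

The subgroup generated by $T$ gives (1). Under $\mathsf{Spin}(3)$ one has $\R^{16}=\mathbb H^4$, so adding this group to $T$ gives (3).

For (2), note that $\Gamma_1=\pm\Gamma_2\cdots\Gamma_9$ lies in $\mathsf{Spin}(9)$, and that $\R^{16}$ splits into eight copies of $\R^2$ under $\Gamma_1$ and $\Gamma_2$. On $\R^4\otimes\R^2$ the group $\exp(\theta\,\Gamma_1\Gamma_2)$ is charge conservation, $T\otimes\Gamma_1$ is a time-reversal of type AII, and $T$ is a chiral symmetry. The model is the four-band Dirac insulator with a single band inversion, whose Kane-Mele invariant is nontrivial by the parity criterion of \cite{FuK}.
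\end{proof}

\appendix

\section{Proofs of Lemma~\ref{l:parent} and Proposition~\ref{p:bary}}\label{app}

\subsection{Relative bounds}

\begin{proof}[Proof of Lemma~\ref{l:parent}]
Suppose first that $(\omega,h)=(\Omega,n)$. Let $\EE_r$ be the partial expectation in $\Omega$ over the complement of $B_r(x)$. Let $P_r$ be the projection onto $\Omega$ inside this ball, and put $N_r=\sum_{y\in B_r(x)}n_y\geq1-P_r$. The differences $D_r=\EE_ra-\EE_{r-1}a$ satisfy $\|D_r\|\leq4f(r-1)$.

If $\Omega(a^2)=0$, then $(\EE_ra)P_r=0$ and $D_rP_r=0$. If also $a\leq\epsilon$, it follows that for every $R$
\begin{equation}\label{e:rel}
a\leq\epsilon\,N_R+4\sum_{r>R}f(r-1)\,N_r\ .
\end{equation}
Taking the largest $R$ with $\epsilon\leq f(R)$ proves (1).

For (2), take the largest $R$ with $(f(0)\,\epsilon)^{1/2}\leq f(R)$, so that $\|(\EE_Ra)P_R\|\leq f(R)$. Then $a'=(1-P_R)(\EE_Ra)(1-P_R)$ is positive, is supported in $B_R(x)$ and lies within $4f(R)$ of $a$. In particular it is $5f$-local.

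For a general pair, apply these results to $\alpha(a\otimes1)$. Then apply $\alpha^{-1}$ and $\mathrm{id}\otimes\omega^-$, and use $\nu^+\leq f*h$.

For (3) we let $a$ act on an additional spectator system as well, on which no expectations are taken. Now $a-\EE_{-1}a=\sum_{r\geq0}D_r$ with $P_rD_rP_r=0$. The Schwarz inequality gives $D_r\leq\|D_r\|(\eta+2\eta^{-1}N_r)$ for $0<\eta\leq1$. Summing and rescaling $\eta$, we find
\[
a-\EE_{-1}a\leq\eta+\eta^{-1}(f'*n)_x\ .
\]
Transferred to $\omega$ as before, this reads $a-(\omega\otimes\mathrm{id})(a)\leq\eta+\eta^{-1}(f'*\nu^+)_x$. Take the spectator to be a second copy of the auxiliary system, and $a=\nu_x$. Then
\[
\nu_x-\nu^-_x-\eta^{-1}(f'*\nu^+)_x\leq\eta\ .
\]
The left side annihilates $\omega\otimes\omega^-$ and is $\eta^{-1}f'$-local. Apply \eqref{e:rel} to its image under $\alpha$, with $\eta=R^{-d-1}$ and $R$ large. This yields
\[
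\nu\leq f'*(\nu^++\nu^-)+\kappa*\nu\ ,
\]
with $\|\kappa\|_1\leq\frac14$ and $\kappa$ bounded by a decay function. For small $c,b>0$ the sum of $\kappa$ against the submultiplicative weight $\exp(c|y|^b)$ is at most $\frac12$. Iterating the inequality therefore proves (3).
\end{proof}

\subsection{The gap and the uniqueness of the ground state}

\begin{proof}[Proof of Proposition~\ref{p:bary}]
We write $o(1)$ for quantities which tend to zero with $\epsilon$, at a rate depending only on $d$ and $f$.

\emph{Reduction to a product state.} Fix $p_0\in P$, and let $\omega^-$, $\Omega$, $\alpha$ and $\nu^\pm$ belong to $\omega_{p_0}$. By \eqref{e:close} we have $\omega_p(\nu^+_x)\leq C\epsilon$ for every $p$. Parts (2) and (1) of Lemma~\ref{l:parent}, applied to $\omega_p$, give $\nu^+_x\leq(f'*h(p))_x+o(1)$. Integrate over $\mu$ and use part~(3). Then $k_x=\alpha(h_x(\mu)+\nu_x^-)$ satisfies
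\[
k_x\geq0\ ,\qquad\Omega(k_x)\leq\epsilon\ ,\qquad n_x\leq(f'*k)_x+o(1)\ .
\]
By part~(2) we can write $k=k^0+v$ with uniformly local terms, where $k^0_x\geq0$, $\Omega(k^0_x)=0$ and $\|v_x\|=o(1)$. Part~(1), applied to $n_x-(f'*k^0)_x$, gives for small $\epsilon$
\begin{equation}\label{e:dom}
n_x\leq(f'*k^0)_x+(\kappa*n)_x\ ,\qquad\|\kappa\|_1\leq\tfrac12\ .
\end{equation}
With this $f'$ put $c=(2\|f'\|_1)^{-1}$ and $\gamma=c/4$.

\emph{The gap in finite volume.} Let $\EE_\Lambda$ be the partial expectation in $\Omega$ outside a finite set $\Lambda$, and let $N_\Lambda=\sum_{x\in\Lambda}n_x$. For $s\in[0,1]$ put
\[
k^s_{x,\Lambda}=\EE_\Lambda(k^0_x+sv_x)-s\,\Omega(v_x)\ ,\qquad H_s=\sum_{x\in\Z^d}k^s_{x,\Lambda}\ .
\]
The sum converges in norm. Applying $\EE_\Lambda$ to \eqref{e:dom} and summing over $x$ gives $H_0\geq cN_\Lambda$, while $H_0$ annihilates $\Omega$.

Suppose that $H_s$ has a simple ground state with gap at least $\gamma$ for all $s\leq s_0$, and let $U_s$ be its spectral flow. For such $s$, the vector $\Omega$ is an eigenvector of
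\[
U_s^*\,\mathcal F_{H_s}(k^s_{x,\Lambda})\,U_s-\mathcal F_{H_0}(k^0_{x,\Lambda})
\]
by (L3). Subtract the eigenvalue and call the result $a_x$. By (L1) and (L2) it is uniformly local at $x$, with norm $o(1)$. Moreover $U_s^*H_sU_s=H_0+\sum_xa_x$ up to a constant. Lemma~\ref{l:parent}(1) gives $\pm\,a_x\leq(\kappa'*n)_x$, with $\|\kappa'\|_1\leq c/2$ for small $\epsilon$. Thus $H_0+\sum_xa_x\geq\frac c2N_\Lambda$, and the gap is at least $2\gamma$. By continuity of the eigenvalues, this holds for all $s\in[0,1]$.

Let $\Lambda$ increase to $\Z^d$. By (L2) the spectral flows and the $a_x$ converge. So the ground states of $H_1$ converge to a ground state of $k$. Furthermore, the limiting flow transforms the derivation defined by $k$ into that defined by $l_x=k^0_x+a_x$, and each $l_x$ annihilates $\Omega$.

\emph{Uniqueness.} We show that every ground state $\xi$ of $l$ equals $\Omega$; see \cite{Ya} for related results. Let $\Lambda=B_R(0)$ and let $\EE^\Lambda$ be the partial expectation in $\Omega$ \emph{inside} $\Lambda$. Sum the ground state inequality over the operators $|\Omega_\Lambda\rangle\langle j|$, where $j$ runs through a homogeneous orthonormal basis. This gives $\sum_x\xi(\EE^\Lambda l_x-l_x)\geq0$, that is
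\begin{equation}\label{e:gs}
\sum_{x\in\Lambda}\xi(l_x)\ \leq\ \sum_{x\in\Lambda}\xi(\EE^\Lambda l_x)+\sum_{x\notin\Lambda}\xi(\EE^\Lambda l_x-l_x)\ .
\end{equation}
Let $Z_R$ stand for a sum $\sum_yf'\big(\big||y|-R\big|\big)\,\xi(n_y)$, with some decay function independent of $R$.

Each observable on the right of \eqref{e:gs} annihilates $\Omega$, is local at $x$, and has norm at most $f'\big(\big||x|-R\big|\big)$. It is therefore the square root of this bound times a uniformly local observable. By Lemma~\ref{l:parent}(1), the right side is at most $Z_R$. For the left side, sum \eqref{e:dom} and the bound on $a_x$ over $x\in\Lambda$, and use $k^0\leq f'*n$ for the terms outside $\Lambda$. This shows that it is at least $\frac c2\,\xi(N_\Lambda)-Z_R$. Altogether
\[
\sum_{|y|\leq R}\xi(n_y)\leq Z_R\ .
\]
Multiply by $(R+R_0)^{-d-2}$ and sum over $R\geq0$. We obtain
\[
\sum_y\frac{\xi(n_y)}{(|y|+R_0)^{d+1}}\ \leq\ C\,\sum_y\frac{\xi(n_y)}{(|y|+R_0)^{d+2}}\ <\ \infty\ ,
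\]
with $C$ independent of $R_0\geq1$. For $R_0>C$ this forces $\xi(n_y)=0$ for all $y$, so $\xi=\Omega$.

\emph{Conclusion.} We have shown that $h(\mu)+\nu^-$ has a unique ground state. Its restriction to the first factor is a ground state of $h(\mu)$. Conversely, any ground state of $h(\mu)$ stacked with $\omega^-$ is a ground state of $h(\mu)+\nu^-$. So $\omega_\mu$ exists and is unique.

The finite-volume Hamiltonian $H_1$ is affine in $\mu$, and has gap at least $\gamma$ for every $\mu$. By (L3) its spectral flow along the segment from $\mu_0$ to $\mu_1$ transports its ground state. In the limit, the generator of this flow is the image under $\alpha$ of the generator \eqref{e:flow} for $h(\mu_0)$ and $h(\mu_1)$, because $\nu^-$ acts on the other factor. Hence $\omega_{\mu_0}\circ\sigma=\omega_{\mu_1}$.
\end{proof}

\end{document}
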